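\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\len}[1]{\|#1\|}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\ex}{ex}

\title{Local Computation and Sublinear Estimation\\
of Matchings in General Graphs in $\Delta^{O(1/\varepsilon)}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

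\begin{document}
\maketitle

\begin{abstract}
A local computation algorithm (LCA) for matching reports the partner of
any given vertex in one fixed matching while reading little of the graph.
For bipartite graphs of maximum degree $\Delta$, Cohen and Roghani [2026]
recently obtained a $(1-\eps)$-approximate LCA with $\Delta^{O(1/\eps)}$
queries, meeting the lower bound of Behnezhad, Roghani, and Rubinstein
[FOCS'23]. Their main open question is whether general graphs admit the
same bound. There, the best known exponent has been quadratic in $1/\eps$
since the work of Yoshida, Yamamoto, and Ito [SIAM J. Comput.'12].

We answer this question affirmatively. For every graph, every
$\Delta\ge2$, and every $\eps$, our LCA answers mate queries to a
$(1-\eps)$-approximate matching with $\Delta^{O(1/\eps)}$ queries and
operations in the worst case. The maximum matching size can be estimated
within $\eps n$ at the same cost.

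The algorithm shortens augmenting paths before it looks for them. It moves
the free vertices of the current matching so that many disjoint augmenting
paths become shorter by any desired constant factor. The number of paths
drops by an absolute constant that does not depend on this factor, which
makes a recursion on path length affordable. The only optimization needed
is a path-packing program solved to constant accuracy.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most
$\Delta$, and let $\nu(G)$ be the size of its largest matching. We ask how
much of $G$ must be read in order to learn one edge of a nearly maximum
matching, or to estimate $\nu(G)$. We seek bounds that do not depend on $n$.

\paragraph{The local computation model.}
A \emph{local computation algorithm} (LCA) \cite{RTVX11,ARVX12} receives
a \emph{mate query} at a vertex, probes the adjacency lists of $G$, and
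returns the partner of that vertex, if it has one. Different invocations
share a random tape and nothing else. For each tape, their answers must
describe a single matching. That matching is \emph{$(1-\eps)$-approximate}
if it has at least $(1-\eps)\nu(G)$ edges. A \emph{size estimator} outputs
only a number, which should be within $\eps n$ of $\nu(G)$.

\paragraph{Known algorithms.}
After the work of Parnas and Ron \cite{PR07} and Nguyen and Onak
\cite{NO08}, Yoshida, Yamamoto, and Ito \cite{YYI12} gave an estimator
whose query complexity has degree exponent $O(1/\eps^2)$. Mansour and
Vardi \cite{MV13} gave an approximation scheme in the LCA model, and Levi,
Rubinfeld, and Yodpinyanee \cite{LRY17} reached
$(\Delta/\eps)^{O(1/\eps^2)}\operatorname{polylog}n$ queries. These
schemes apply to all graphs. They simulate $\Theta(1/\eps)$ nested phases
of augmentation, and the costs of the phases multiply.

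Cohen and Roghani \cite{CR26} reduced the bound to $\Delta^{O(1/\eps)}$
for bipartite graphs, by sampling exactly from the iterates of an
area-convex optimization method. On general graphs their algorithm solves
the fractional relaxation. Because of odd cycles, this determines $\nu(G)$
only up to a factor of $3/2$. They pose the integral problem in general
graphs, for both queries and operations, as their main open question.

\paragraph{Known lower bounds.}
Behnezhad, Roghani, and Rubinstein \cite{BRR23} showed that both tasks
need $\Delta^{\Omega(1/\eps)}$ queries when $\eps\le0.01$ and
$\log^4n\le\Delta\le n^\eps$. Their hard instances are bipartite.

\subsection{Our results}

We remove the bipartiteness assumption, with no additional factor
depending on $\eps$ or $n$.

\begin{theorem}[Local computation and estimation]\label{thm:main}
Let $G$ be any graph with $n$ vertices and maximum degree at most
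$\Delta\ge2$, and let $0<\eps<1/2$.
\begin{enumerate}[label=(\alph*)]
\item There is a randomized LCA for a matching $M$ of $G$ with
\[
\E|M|\ge(1-\eps/10)\,\nu(G)
\qquad\text{and}\qquad
\Prob\{|M|\ge(1-\eps)\nu(G)\}\ge0.9
\]
that makes $\Delta^{O(1/\eps)}$ graph queries per mate query.
\item For $0<\zeta<1/2$, there is an estimator that makes
$\Delta^{O(1/\eps)}\log(2/\zeta)$ graph queries and is within $\eps n$ of
$\nu(G)$ with probability at least $1-\zeta$.
\end{enumerate}
Both bounds are worst case and also bound the computational work. The
answers of the LCA form a matching for every random tape.
\end{theorem}

In the parameter range of \cite{BRR23}, the query complexity of both tasks
on general graphs is therefore $\Delta^{\Theta(1/\eps)}$. The absolute
constant in our exponent is very large, and we have not tried to reduce it.
The proof does not use the optimizer or sampler of \cite{CR26}, so it also
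gives a different proof of the bipartite bound.

One ingredient may be useful elsewhere.

\begin{theorem}[Local fractional packing, informal]
For every fixed accuracy, near-optimal fractional matchings and fractional
vertex covers of a hypergraph of rank $k$ and maximum degree $D$ can be
computed locally with $(2^kD)^{O(1)}$ queries.
\end{theorem}

The precise statement is Theorem~\ref{thm:pack}.

\subsection{Technical overview and roadmap}

A matching that is $\delta\nu(G)$ edges short of maximum has
$\Omega(\delta\nu(G))$ disjoint augmenting paths of length
$L=O(1/\delta)$. Suppose that we could gain a constant fraction of this
number at query overhead $\Delta^{O(L)}$. Then each halving of $\delta$
would cost $\Delta^{O(1/\delta)}$, and the exponents would sum to
$O(1/\eps)$. A maximal set of paths guarantees only a $\Theta(1/L)$
fraction. We obtain a constant fraction in four steps.

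\paragraph{Packing paths fractionally.}
Section~\ref{sec:pack} computes a fractional packing of short augmenting
paths, together with dual prices on the vertices. Put
$m=\Theta(L\log\Delta)$. Path weights change by factors $m^{\Theta(1)}$
per round, so $O(m/\log m)$ rounds suffice. Each round is simulated with
branching $m^{O(1)}$, for a total of $2^{O(m)}$. The usual multiplicative
prices move too slowly to control such large steps, so we add a second
price, quadratic in the current load, that reacts at once.

\paragraph{Cutting paths at a barrier.}
Under the dual prices, most of the packed paths are nearly shortest. In
Section~\ref{sec:barrier} we run Edmonds' search with these prices and
stop it at a random point shortly before it could find an augmenting path.
A nearly shortest path then splits into two \emph{arms} inside the
explored region and a short \emph{core} outside it. Once blossoms are
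contracted, all arms lie in one bipartite graph.

\paragraph{Moving the free vertices.}
We sample paths from the packing and move free vertices to the ends of
the sampled cores. The sampled paths themselves may overlap badly.
Section~\ref{sec:sample} shows that rerouting repairs this: almost all
sampled ends can be reached by disjoint arms, and a constant fraction of
them can be joined by disjoint paths about as short as the cores. Finding
the arms is a bipartite problem, which we solve in
Section~\ref{sec:short}. Flipping them gives a matching of the same size
with many short augmenting paths.

\paragraph{Recursion.}
For any constant $\sigma>0$, these steps reduce the path length from $L$
to $\sigma L$. Their cost depends on $\sigma$, but the fraction of paths
retained does not. The exponent $X(L)$ of $\Delta$ therefore satisfies
\[
X(L)\le J\cdot X(\sigma KL)+O_\sigma(L)
\]
for absolute constants $J$ and $K$. Taking $\sigma=1/(2JK)$ gives
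$X(L)=O(L)$ (Section~\ref{sec:lca}).

\subsection{Broader context}

\paragraph{Blossoms.}
Reductions from general to bipartite matching are known in the streaming
and dynamic models; see McGregor \cite{McG05} and, recently, Chen
\cite{Che26}. They use a number of adaptive steps that grows with
$1/\eps$, and a direct local simulation multiplies the costs of these
steps. We use the primal--dual search of Edmonds \cite{Edm65}, in the form
presented by Gabow \cite{Gab17}. Our local description of its blossoms is
a weighted version of the description by levels and tenacity due to Micali
and Vazirani \cite{MV80}.

\paragraph{Reweighting and sampling.}
Large multiplicative steps go back to Clarkson \cite{Cla95} and were
applied to matching by Assadi \cite{Ass24}. Multiplicative prices are
standard in fractional packing \cite{PST95}. Our simulation discards most
candidates using only early rounds, as in \cite{KMNT20,Gha22,MRRS26}. The
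last of these papers gives an integral $O(\log D)$-approximate hypergraph
vertex cover with $k^{O(\log D)}$ queries. The leave-one-out count in
Section~\ref{sec:cores} is modeled on the sampling lemmas of
\cite{Cla95,GW01}. Bipartite rounding is done by degree halving, following
\cite{Fis17,AKO18,CR26}.

\section{Preliminaries}

\subsection{Query and computation model}

We work in the model of \cite{CR26}. A graph query asks for the degree or
the $i$-th neighbor of a vertex. Work counts bit operations on numbers,
with unit cost for a random bit, a uniformly random vertex, or an
operation on vertex identifiers. Storing and addressing the random tape is
free.

A \emph{local procedure} answers queries about one output object. It has
oracle access to $G$ and to its inputs, and it has its own random tape.
Its \emph{cost} is the worst-case number of oracle calls and operations per
query. When local procedures are composed, their costs at most multiply.
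Their tapes are independent, so the guarantee of each applies
conditionally on its input. Powers of two may have negative exponents.

\subsection{Tools}

Paths are simple, and \emph{disjoint} means vertex-disjoint. Fix a matching
$M$. The \emph{length} $\len P$ of an alternating path is its number of
edges outside $M$. An \emph{even path} or \emph{odd path} is an
alternating path that starts at a free vertex and has an even or odd number
of edges. Let $r_L(M)$ be the maximum number of disjoint augmenting paths
of length at most $L$. A \emph{packing} $f$ gives nonnegative weights to
paths or hyperedges, with total weight at most one at each vertex. For a
nonnegative vector $x$, we write $|x|$ for the sum of its entries and $x(P)$
for their sum over $P$.

\begin{lemma}[{Short paths; cf.\ \cite{HK73}}]\label{lem:hk}
For matchings $M$ and $M'$, at least $|M'|-|M|-|M'\setminus M|/L$
components of $M\oplus M'$ are $M$-augmenting paths of length at most $L$.
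\end{lemma}
\begin{proof}
At least $|M'|-|M|$ components are augmenting, and their total length is at
most $|M'\setminus M|$.
\end{proof}

\begin{theorem}[Edmonds \cite{Edm65}]\label{thm:polytope}
A vector $z\ge0$ on the edges of a multigraph is a convex combination of
matchings if and only if it sums to at most $1$ at each vertex and to at
most $(|B|-1)/2$ inside each odd vertex set $B$.
\end{theorem}

\begin{corollary}[Superposing paths]\label{cor:cone}
Give weights $x_Y\ge0$ to alternating paths $Y$ for which $M\oplus Y$ is a
matching, with total weight at most $1/2$ at each vertex. Then some random
matching has edge marginals
\[
z=\mathbf 1_M+\sum_Yx_Y(\mathbf 1_{M\oplus Y}-\mathbf 1_M).
\]
\end{corollary}
\begin{proof}
On the edges at any one vertex, $z$ is a convex combination of matchings
in which $M$ has weight at least $1/2$. This gives nonnegativity and the
degree constraints. Let $B$ be odd. If $M$ has $(|B|-1)/2$ edges inside
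$B$, no term of the sum increases the total inside $B$. Otherwise three
vertices of $B$ are not matched inside $B$. Each has $z$-degree at most
$1/2$ inside $B$, so the total is at most $(|B|-3/2)/2$.
\end{proof}

\begin{theorem}[{Gallai--Edmonds; see \cite[Section~3.2]{LP86}}]
Let $M$ be a maximum matching of a graph $H$. Let $D$ be the set of last
vertices of even paths, and let $A$ be the set of their neighbors outside
$D$. Each component of $H[D]$ has exactly one vertex, its base, that is not
matched inside the component. Every vertex of $A$ is matched to a base.
\end{theorem}

\begin{corollary}\label{cor:ge}
Let $M$ be a maximum matching.
\begin{enumerate}[label=(\alph*)]
\item Suppose that an odd path ends at $x$, and that an alternating path
from $x$ to $x'$ has its first and last edges in $M$. Then an even path
ends at $x$ or at $x'$.
\item If two odd paths end at $x$ and have no other common vertex, then no
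even path ends at $x$.
\end{enumerate}
\end{corollary}
\begin{proof}
Follow an alternating path that starts at a free vertex, or that starts in
$A$ with an edge of $M$. By induction, each of its $M$-edges ends in $D$,
and it enters components of $H[D]$ only through their bases. In (a), $x$
has a neighbor in $D$. If $x\notin D$, then $x\in A$ and hence $x'\in D$.
In (b), if $x\in D$, then both paths visit the base of its component before
reaching $x$.
\end{proof}

\begin{theorem}[Shapley \cite{Sha62}]\label{thm:shapley}
In an edge-weighted bipartite graph, the maximum weight of a matching whose
right endpoints lie in $W$ is a monotone submodular function of $W$.
\end{theorem}

\begin{lemma}[{Degree halving; cf.\ \cite{Fis17,AKO18,CR26}}]\label{lem:halve}
Let $N\ge2$ be a power of two and let $0<\xi<1$. In a bipartite multigraph
of maximum degree at most $N$, a local procedure of cost
$(N/\xi)^{O(\log N)}$ outputs a matching that contains each edge with
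probability between $(1-\xi)/N$ and $1/N$.
\end{lemma}
\begin{proof}
Let $p$ be the largest power of two not exceeding $\xi/(2\log_2N)$. Repeat
the following step $\log_2N$ times. At each vertex, pair the incident edges
in order of their identifiers. The pairs link the edges into paths and even
cycles. Delete each edge independently with probability $p$, and then
delete every remaining piece with more than $4/p^2$ edges. In each other
piece, keep one of its two alternating classes, chosen by a fair coin
attached to its smallest identifier.

The degree bound halves. An edge is deleted with probability at most
$p+2(1-p)^{2/p^2}\le2p$, so it survives the step with conditional
probability between $(1-2p)/2$ and $1/2$. Listing the surviving edges at a
vertex takes $O(N/p^2)$ lists from the previous step.
\end{proof}

\section{Local fractional packing}\label{sec:pack}

In this section the input is a hypergraph, possibly with parallel edges.
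An oracle lists the edges through a given vertex.

\begin{theorem}\label{thm:pack}
Fix a power of two $\eta\le1/4$. Suppose that every edge has at most $m$
vertices and every vertex lies in at most $2^m$ edges. Let each edge $P$
have an $m$-bit dyadic demand $d_P\in[2\eta,1]$. A local procedure of cost
$2^{O_\eta(m)}$ outputs a packing $f$ and prices $y_v\in[0,1]$ such that
$y(P)\ge d_P-\eta$ for every edge $P$ and every tape, and
\begin{equation}\label{eq:gap}
\E|y|\le\E\sum_Pf_P(d_P+\eta).
\end{equation}
Each $f_P$ is a multiple of $1/N$, for a power of two $N=O_\eta(m^5)$. The
prices are dyadic numbers with $\operatorname{poly}(m)$ bits.
\end{theorem}

\subsection{The iteration}

Put $\alpha=\eta/32$. After increasing $m$ by a factor $O_\eta(1)$, we may
assume that $m=R^{10}$ and $R=\beta^{1/\alpha}$, where $\beta$ is a power
of two that is sufficiently large in terms of $\eta$. Let
$\gamma=\alpha/(2R^8)$, and let $T$ be a power of two between
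$2m/\log_2\beta$ and $4m/\log_2\beta$.

Start with weights $w_P^0=2^{-m}$ and with $u_v^0=0$. In round
$t=0,\dots,T-1$, the \emph{load} of $v$ is $\ell_v^t=\sum_{P\ni v}w_P^t$.
Each vertex obtains an estimate $\hat\ell_v^t\ge0$, which we call
\emph{accurate} if $\ell_v^t-\alpha\le\hat\ell_v^t\le\ell_v^t$. Its price is
\[
p_v^t=u_v^t+(\hat\ell_v^t)^2/R^{14}.
\]
An edge is \emph{cheap} if $p^t(P)<d_P$. Writing
$\tilde u_v^t=u_v^t+\alpha/m$, we update
\begin{equation}\label{eq:update}
w_P^{t+1}=
\begin{cases}Rw_P^t&\text{if $P$ is cheap,}\\
w_P^t/\beta&\text{otherwise,}\end{cases}
\qquad
u_v^{t+1}=(1-\gamma)u_v^t+\gamma\hat\ell_v^t\tilde u_v^t.
\end{equation}
Let $\bar w$, $\bar\ell$, and $\bar p$ be the averages over the $T$ rounds.

\begin{lemma}[Convergence]\label{lem:conv}
If all estimates are accurate, then all loads are at most $2R^8$, and
\begin{enumerate}[label=(\alph*)]
\item $\bar p(P)\ge d_P-2\alpha$ for every edge $P$;
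\item $\bar\ell_v\le1+5\alpha$ for every vertex $v$;
\item $|\bar p|\le\sum_P\bar w_P(d_P+5\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Initial loads are at most one. If $\ell_v^t>2R^7$, then $p_v^t\ge1$, no
edge through $v$ is cheap, and the load decreases. Otherwise
$\ell_v^{t+1}\le2R^8$. This proves the load bound. Hence
$\gamma\ell_v^t\le\alpha$, and
\begin{equation}\label{eq:u}
(1-\gamma)(1+\gamma\hat\ell_v^t)
\le\tilde u_v^{t+1}/\tilde u_v^t
\le1+\gamma\hat\ell_v^t\le1+\alpha.
\end{equation}

(a) If $P$ is cheap in $k$ rounds, then
$2^{-m}\beta^{k/\alpha-T}\le w_P^T\le2^m$. The choice of $T$ gives
$k\le2\alpha T$. In every other round, $p^t(P)\ge d_P$.

(b) While $u_v^t\ge1$, the load of $v$ falls by the factor $\beta$ per
round. Applying \eqref{eq:u} from the last round with $u_v<1$ shows that
$\tilde u_v^T\le(1+\alpha)e^{3\alpha}\le2$. The lower bound in
\eqref{eq:u} then gives
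\[
\gamma\sum_{t<T}\bigl((1-\alpha)\hat\ell_v^t-(1+\alpha)\bigr)
\le\ln(2m/\alpha)\le\alpha\gamma T.
\]
The last step holds for large $\beta$, because
$\gamma T\ge\alpha R^2/\log_2\beta$. Thus
$\bar\ell_v\le(1+2\alpha)/(1-\alpha)+\alpha\le1+5\alpha$.

(c) We bound the two parts of the price separately. Put
$A_t=\sum_Pw_P^t\tilde u^t(P)$. Summing the second update in
\eqref{eq:update} over $t$ and $v$ gives $\sum_t|u^t|\le\sum_tA_t$. If
$t=0$, or if $P$ was cheap in round $t-1$, then
$\tilde u^t(P)\le(1+\alpha)(d_P+\alpha)$. By \eqref{eq:u}, the other edges
contribute at most $2A_{t-1}/\beta$ to $A_t$. Therefore
\[
\sum_{t<T}|u^t|\le\frac{1+\alpha}{1-2/\beta}\sum_{t<T}\sum_Pw_P^t(d_P+\alpha)
\le\sum_{t<T}\sum_Pw_P^t(d_P+4\alpha).
\]
For a cheap edge, Cauchy--Schwarz gives
$\ell^t(P)\le\sqrt{mR^{14}}+\alpha m\le2R^{12}$. Let $a^t$ be the vector
of loads due to cheap edges. Then
\[
\|a^t\|_2^2\le\sum_{P\text{ cheap}}w_P^t\,\ell^t(P)\le2R^{11}|w^{t+1}|.
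\]
Since $\ell^{t+1}\le\ell^t/\beta+Ra^t$, we get
$\|\ell^{t+1}\|_2^2\le\frac12\|\ell^t\|_2^2+4R^{13}|w^{t+1}|$. Also
$\|\ell^0\|_2^2\le m|w^0|$. Hence
$\sum_{t<T}\|\ell^t\|_2^2\le8R^{13}\sum_{t<T}|w^t|$. The quadratic terms
thus contribute at most $(8/R)|\bar w|\le\alpha|\bar w|$ to $|\bar p|$.
\end{proof}

\subsection{Estimating the loads}

Let $N=m^5$. To estimate $\ell_v^t$, give each edge $P\ni v$ a uniform
number $\omega_P\in[0,1)$. These numbers are read from a part of the tape
reserved for $(v,t)$. Define
\[
C_j=\{P\ni v:\ \omega_P<NR^{t-j}w_P^j\},\qquad 0\le j\le t.
\]
Weights grow by at most the factor $R$ per round, so
$C_0\supseteq\dots\supseteq C_t$. We compute these sets in order. To obtain
$C_{j+1}$, it suffices to know the estimates of rounds $0,\dots,j$ at the
vertices of the edges in $C_j$. If some $|C_j|$ exceeds $m^7R^{t-j}$, we
\emph{abort} and return zero. Otherwise we return
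\[
\sum_{P\in C_t}\max\{w_P^t,1/N\}-\alpha/2,
\]
truncated to $[0,2R^8]$.

\begin{lemma}[Cost and accuracy]\label{lem:est}
All estimates at one vertex can be computed at cost $2^{O_\eta(m)}$.
Condition on the rounds before $t$, and suppose that $\ell_v^j\le2R^8$ for
all $j\le t$. Then the estimate at $(v,t)$ aborts or is inaccurate with
probability at most $2^{-m^3}$.
\end{lemma}
\begin{proof}
Let $a_t$ be the maximum number of estimates evaluated in computing those
of rounds $0,\dots,t$ at one vertex. Then $a_0=1$ and
\[
a_t\le1+a_{t-1}+\sum_{j<t}m^8R^{t-j}a_j.
\]
Induction gives $a_t\le m^{10t}\le2^{400m/\alpha}$. Each evaluation takes
$2^{O_\eta(m)}$ further work. All numbers are dyadic with
$\operatorname{poly}(m)$ bits, so that many bits of each $\omega_P$ suffice.

The loads are at most $m$, so $\E|C_j|\le m^6R^{t-j}$. By the Chernoff
bound, an abort has probability at most $T2^{-m^7}$. The sum over $C_t$
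has mean $\ell_v^t$, and its nonconstant terms are independent and lie in
$[0,1/N]$. By Bernstein's inequality, it deviates by more than $\alpha/2$
with probability at most $2\exp(-\alpha^2m^4/12)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
Run the iteration with these estimates. Put $y_v=\min\{1,\bar p_v\}$.
Obtain $f_P$ by rounding $(1-6\alpha)\bar w_P$ to an adjacent multiple of
$1/N$, independently and without bias. Then make two repairs. If an edge
has $y(P)<d_P-\eta$, set the prices of its vertices to one. If a vertex has
$f$-load above one, set $f$ to zero on its edges. The output is now feasible
for every tape, and its cost is $2^{O_\eta(m)}$.

To prove \eqref{eq:gap}, consider an \emph{ideal run} on the same tape. In
this run, every aborted or inaccurate estimate is replaced by the true
load, and no repairs are made. Denote its quantities by a superscript
$\circ$. Lemma~\ref{lem:conv}(c) gives
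\[
\E|\bar p^\circ|\le\E\sum_Pf_P^\circ(d_P+20\alpha).
\]
A \emph{fault} at a vertex is a replaced estimate or an $f^\circ$-load
above one. By Lemma~\ref{lem:conv}(b), the load before rounding is at most
$1-\alpha$. Hence $f_P^\circ\le1$, and an overload has probability at most
$e^{-\alpha^2N/3}$. At most $(m2^m)^{T+2}\le2^{m^2}$ vertices lie within
distance $T+2$ of a vertex $v$. By Lemma~\ref{lem:est}, with probability at
least $1-2^{-m^2}$ none of them has a fault. Information travels distance
one per round. In that event, therefore, $y_v\le\bar p_v^\circ$ and
$f_P=f_P^\circ$ for all $P\ni v$.

Isolated vertices have price zero. If there are $n'$ other vertices, we
obtain
\[
\E|y|\le\E\sum_Pf_P(d_P+20\alpha)+2^{m+2-m^2}n'.
\]
A maximal family of disjoint edges has at least $n'/(m^22^m)$ members, each
of price at least $\eta$. The last term is thus at most $\alpha\E|y|$.
Rearranging gives \eqref{eq:gap}.
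\end{proof}

\section{Cutting augmenting paths at a barrier}\label{sec:barrier}

We return to a graph $G$ with a matching $M$.

\begin{definition}
A \emph{barrier} consists of a set $I$ of \emph{inner} vertices and a
family $\cB$ of disjoint subsets of $V\setminus I$, called
\emph{blossoms}, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each blossom has exactly one vertex, its \emph{base}, that is not
matched inside it. The base is joined to every vertex of the blossom by an
alternating path in the blossom with an even number of edges.
\item Every free vertex is a base, and $I$ is the set of mates of the
other bases.
\end{enumerate}
\end{definition}

A blossom may be a single vertex. The set $U$ of vertices outside the
barrier is perfectly matched by $M$. An \emph{arm} is an even path that
passes alternately through blossoms and single inner vertices, entering each
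blossom at its base. Its last vertex is its \emph{tip}. An augmenting path
is \emph{regular} if it consists of two disjoint arms and a \emph{core}
that joins their tips and has all its interior vertices in $U$. A core may
be a single edge.

\begin{proposition}\label{prop:barrier}
Let $\theta\le1/16$ and $L\ge1$ be powers of two. Given $M$, a local
procedure of cost $\Delta^{O_\theta(L)}$ outputs a barrier and a packing
$f$ of regular augmenting paths with $\E|f|\ge r_L(M)/8$. Each packed path
has length at most $2L$, and its core has length at most
\[
h:=10\theta L+2.
\]
The paths in property (i) of the barrier can be chosen of length at most
$2L$.
\end{proposition}

We will check regularity by the following criterion.

\begin{lemma}\label{lem:regular}
An augmenting path $P$ is regular if
\begin{enumerate}[label=(R\arabic*)]
\item every edge of $P\setminus M$ with one end in $I$ has its other end
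in a blossom, and
\item every maximal subpath of $P$ within a blossom contains the base.
\end{enumerate}
\end{lemma}
\begin{proof}
The path contains the $M$-edge at each of its interior vertices. Start from
a maximal subpath in a blossom. By (R2), the base is one of its ends. If
the base is not free, $P$ continues from it to an inner vertex. By (R1), it
next enters another blossom along an edge outside $M$, and by (R2) it
proceeds to the base of that blossom. Continuing, we trace an arm backward
to an end of $P$. Thus every vertex of $P$ outside $U$ lies on the longest
arm from one of the two ends. These two arms are disjoint, because an arm
within $P$ can be traced backward from a base in only one way.
\end{proof}

\subsection{Edmonds' search}

Let $c$ be a cost that is zero on $M$ and positive on the other edges.
Suppose that every augmenting path costs more than $2t_0$. We recall the
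search of \cite{Edm65}, run for time $t\in[0,t_0]$. This is the procedure
in \cite[Section~3.1]{Gab17}, with weights $-c$ and vertex duals $-\pi$.

The search grows an alternating forest whose nodes are blossoms and inner
vertices. Vertices in blossoms are \emph{outer}. Initially the free
vertices are singleton blossoms and all variables are zero. The potential
$\pi_v$ grows at rate $1$ while $v$ is outer and falls at rate $1$ while
$v$ is inner. A variable $z_B$ grows at rate $2$ while $B$ is a node of the
forest, and keeps its value after $B$ is absorbed into a larger blossom. Put
\[
\slack(uv)=c(uv)-\pi_u-\pi_v+\sum_{B\ni u,v}z_B,
\]
where the sum includes absorbed blossoms. An edge of slack zero is
\emph{tight}. When an edge from an outer vertex to a vertex $v$ outside the
forest becomes tight, $v$ joins as an inner vertex and its mate as a
singleton blossom. When an edge between two blossoms of one tree becomes
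tight, the cycle that it closes is contracted to a new blossom. A tight edge
between blossoms of different trees would give an augmenting path of cost
$2t$, so none occurs. We use the standard invariants of the search.
\begin{enumerate}[label=(E\arabic*)]
\item The nodes of the forest form a barrier. All slacks are nonnegative.
The edges of $M$, of the forest, and of the contracted cycles are tight.
\item Every outer vertex is the tip of an arm of tight edges. This arm
meets each current or absorbed blossom, if at all, in one subpath that
contains the base.
\end{enumerate}

Let $P$ be an even or augmenting path. Let $k_B(P)$ count its maximal
subpaths in $B$ that avoid the base of $B$. Such a subpath has one more edge
in $M$ than outside $M$, whereas a subpath containing the base has equally
many. Free vertices have potential $t$. Adding the slacks of
$P\setminus M$ and subtracting those of $P\cap M$ therefore gives
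\begin{equation}\label{eq:slack}
\sum_{e\in P\setminus M}\slack(e)+\sum_Bz_Bk_B(P)=
\begin{cases}
c(P)-t+\pi_v&\text{if $P$ is an even path to $v$,}\\
c(P)-2t&\text{if $P$ is augmenting.}
\end{cases}
\end{equation}

We cannot afford to simulate the search step by step. Instead we read its
state from the \emph{levels}. The level $\lambda(v)$ is the least cost of an
even path to $v$, or infinity if there is none.

\begin{lemma}[Levels determine the search]\label{lem:levels}
At every time $t\le t_0$:
\begin{enumerate}[label=(\alph*)]
\item $\lambda(v)\ge t-\pi_v$, with equality if $v$ is outer. The base of a
blossom has the least level in it, and every vertex of level below $t$ is
outer.
\item If the forest does not change at time $t$, its nonsingleton blossoms
are the components formed by the edges $uv$ with
$\lambda(u)+\lambda(v)+c(uv)<2t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The left side of \eqref{eq:slack} is nonnegative. It vanishes for the
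arm in (E2), which passes through the base. A vertex that is not outer has
$\pi_v\le0$.

(b) If $uv$ lies in no blossom, then $c(uv)\ge\pi_u+\pi_v$, and (a) gives
$\lambda(u)+\lambda(v)+c(uv)\ge2t$. Conversely, each blossom is connected by
the edges of the cycles contracted within it. Let $uv$ be such an edge,
contracted at time $t'<t$. Just after the contraction, both ends are outer
and $c(uv)=\pi_u+\pi_v$. By (a), $\lambda(u)+\lambda(v)+c(uv)=2t'$.
\end{proof}

\subsection{Stopping at random}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
\emph{Costs.}
Put $\eta=\theta^3$ and $d_P=1-\len P/(2L)$. Apply Theorem~\ref{thm:pack},
with $m=O(L\log\Delta)$, to the augmenting paths with $d_P\ge2\eta$. Let
$f^0$ and $y$ be its output. A path of length at most $L$ has price at
least $1/2-\eta$, so \eqref{eq:gap} gives $\E|f^0|\ge r_L(M)/4$.

Define $c(uv)=y_u+y_v+1/(2L)$ for $uv\notin M$, and let $t_0=1/2-\eta$.
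Every augmenting path has $c(P)=y(P)+1-d_P>2t_0$, whether or not
$d_P\ge2\eta$. Call $\ex(P)=c(P)-2t_0$ its \emph{excess}. Since
$\sum_Pf_P^0y(P)\le|y|$, inequality \eqref{eq:gap} gives
\begin{equation}\label{eq:excess}
\E\sum_Pf_P^0\ex(P)\le3\theta^3\,\E|f^0|.
\end{equation}

\emph{The barrier.}
Choose $t\in[t_0-\theta^2,t_0]$ and $s\in[t_0-2\theta,t_0-\theta]$
uniformly and independently, once for the whole graph. Let $\cB$ consist of
the blossoms at time $t$ that contain a vertex of level at most $s$. Let
$I$ consist of the mates of their bases. This is a barrier, and its
blossoms contain every vertex of level at most $s$. Let $f$ be the
restriction of $f^0$ to the paths that satisfy (R1), (R2), and
$\ex(P)\le\theta$.

\emph{The retained weight.}
Fix $y$ and a path $P$. By \eqref{eq:slack} at time $t_0$, the times at
which some current blossom has $k_B(P)\ge1$ have total measure at most
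$\ex(P)/2$. Thus (R2) fails with probability at most $\ex(P)/(2\theta^2)$.

Now fix $t$. Suppose that $uv$ violates (R1), with $u\in I$. The mate of
$u$ has level at most $s$ and potential $-\pi_u$. The vertex $v$ either is
not outer or has level above $s$. By Lemma~\ref{lem:levels}(a),
\[
\pi_v\le t-s\le-\pi_u.
\]
Since $u$ lies in no blossom, this confines $s$ to an interval of length at
most $\slack(uv)$. Sum over the edges of $P\setminus M$ and their two
orientations. By \eqref{eq:slack}, (R1) fails with probability at most
$2(c(P)-2t)/\theta\le2\ex(P)/\theta+4\theta$.

The indicator of $\ex(P)>\theta$ is at most $\ex(P)/\theta$. Altogether,
$P$ is discarded with probability at most $\ex(P)/\theta^2+4\theta$. By
\eqref{eq:excess}, $\E|f|\ge(1-7\theta)\E|f^0|\ge r_L(M)/8$.

\emph{The cores.}
Let $P$ be retained, and suppose that its core is not a single edge.
Extend each arm by two edges. This gives an even path that ends in $U$ and
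hence costs more than $s$. The remaining edges of $P$ cost at most
$c(P)-2s\le5\theta$, so at most $10\theta L$ of them lie outside $M$. The
core has length at most $h$.

\emph{Locality.}
A path of cost below one has length below $2L$. Levels below one can thus
be found by enumerating paths, at cost $\Delta^{O(L)}$. An outer vertex has
level $t-\pi_v\le2t<1$, which bounds the length of its arm in (E2). Blossoms
therefore have diameter $O(L)$, and Lemma~\ref{lem:levels}(b) determines
the barrier at a vertex from its radius-$O(L)$ neighborhood.

Finally, $\eta$ and all costs are multiples of $2^{-b}$ for a known
$b=\operatorname{poly}(m)$. The output depends only on which intervals
between multiples of $2^{-b-1}$ contain $s$ and $t$. We draw these intervals
using $O(b)$ random bits.
\end{proof}

\section{Sampling the tips}\label{sec:sample}

Fix an output of Proposition~\ref{prop:barrier}, and put $F=|f|$ and
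$\rho=2^{-8}$. Let $S$ contain each path $P$ independently with probability
$\rho f_P$. The two results of this section are existence statements. The
algorithm does not compute the optimal families used in their proofs.

\subsection{Joining the sampled tips}\label{sec:cores}

Form a graph $H_S$ from $G[U]$ as follows. For each $P\in S$, add two new
vertices, called \emph{terminals}, as private copies of its tips. Attach
them by the first and last edges of its core. In this subsection, we
identify $P$ with its core and write $M$ for the restriction of the
matching to $U$. Each $P\in S$ is then an augmenting path in $H_S$ of length
at most $h$.

\begin{proposition}\label{prop:cores}
The maximum number of disjoint augmenting paths of length at most $6h$ in
$H_S$ has expectation at least $\rho F/8$.
\end{proposition}

Let $\cQ(S)$ be a family of disjoint augmenting paths in $H_S$ that
maximizes $\sum_Q(6h-\len Q)$. Break ties by a fixed order on families that
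does not depend on $S$. Each member has length at most $6h$. Write $r(S)$
for the size of the family and $M_S$ for the result of augmenting $M$ along
it. For the rest of this subsection, the \emph{cost} of a path is its number
of edges outside $M\cup M_S$, and even and odd paths refer to $M_S$.

Augmenting $M_S$ along a path of cost $k$ gives $r(S)+1$ disjoint
$M$-augmenting paths of total length at most $|M_S\setminus M|+k$.
Optimality forces $k\ge6h$. Consequently,
\begin{equation}\label{eq:max}
\text{$M_S$ is maximum in its union with any paths of $H_S$ of total cost
below $6h$.}
\end{equation}

Let $Z(S)$ be the set of vertices of $U$ that end an odd path of cost at
most $h$ in $H_S$, but no even path of cost at most $3h$. We say that $S$
\emph{catches} a core $P$, sampled or not, if $P$ has a subpath with both
ends in $Z(S)$ whose first and last edges are in $M$. We show that little
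weight can be caught, yet almost every sampled core is caught by the others.

\begin{lemma}\label{lem:few}
For every $S$, the cores caught by $S$ satisfy $\sum\rho f_P\le2r(S)$.
\end{lemma}
\begin{proof}
Consider an $M_S$-alternating path between two vertices of $Z(S)$ whose
first and last edges are in $M_S$. Its cost exceeds $2h$. Otherwise, add an
odd path of cost at most $h$ to one of its ends. Then \eqref{eq:max} and
Corollary~\ref{cor:ge}(a) would give an even path of cost at most $3h$ to a
vertex of $Z(S)$.

Let $\mu$ be the sum in the statement. Apply Corollary~\ref{cor:cone} in
$G[U]$ to one witnessing subpath of each caught core, with weights
$\rho f_P$. The resulting random matching $X$ covers $U\setminus Z(S)$. In
expectation it misses $2\mu$ vertices of $U$, and
$\E|X\setminus M|\le h\mu$.

The matching $M_S$ covers $U$ and $2r(S)$ terminals. In expectation, at
least $\mu-r(S)$ components of $X\oplus M_S$ therefore join two vertices of
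$U$ missed by $X$. Each of them costs more than $2h$, and together they
cost at most $|X\setminus M|$. Hence $2h(\mu-r(S))\le h\mu$.
\end{proof}

\begin{lemma}\label{lem:many}
For every $S$, all but at most $4r(S)$ cores $P\in S$ are caught by
$S\setminus\{P\}$.
\end{lemma}
\begin{proof}
Call $P\in S$ \emph{idle} if $\cQ(S)$ uses neither of its terminals. At
most $2r(S)$ cores are not idle. An idle core meets $\cQ(S)$, since
otherwise it could be added to that family.

Let $p$ be a terminal of an idle core. Follow the core from $p$ to its
first vertex $w(p)$ on a path $Q\in\cQ(S)$. This \emph{segment} is an odd
path of cost at most $h$, and $M$ and $M_S$ agree on its edges. Orient $Q$
so that its $M_S$-edge at $w(p)$ leaves $w(p)$, and assign $p$ to this
oriented path. For each oriented path, call one assigned terminal with the
earliest $w(p)$ its \emph{leader}. There are at most $2r(S)$ leaders.

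Let $P$ be an idle core that contains no leader. Then
$\cQ(S\setminus\{P\})=\cQ(S)$. Let $p$ be a terminal of $P$, let $Y$ be its
segment, and let $p'$ be the leader of its oriented path $Q$. Continue the
segment of $p'$ along $Q$ up to $w(p)$. This gives an odd path $Y'$ in
$H_{S\setminus\{P\}}$. It costs at most $h$, because the edges of $Q$ cost
nothing.

Let $x$ be the first vertex of $Y$ on $Y'$. The path $Y$ reaches $x$ by an
edge outside $M_S$: either $x=w(p)$, or the mate of $x$ is also on $Y'$. If
$Y'$ reached $x$ by an edge of $M_S$, the parts of $Y$ and $Y'$ up to $x$
would form an augmenting path of cost at most $2h$, contrary to
\eqref{eq:max}. These parts are therefore two odd paths with only $x$ in
common. By \eqref{eq:max} and Corollary~\ref{cor:ge}(b), no even path of
cost at most $3h$ ends at $x$. Hence $x\in Z(S\setminus\{P\})$.

The other terminal of $P$ gives a vertex $x'\in Z(S\setminus\{P\})$ in the
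same way. The two segments of $P$ are disjoint, because $P$ shares an
$M$-edge with $\cQ(S)$. They reach $x$ and $x'$ by edges outside $M$. So the
subpath of $P$ from $x$ to $x'$ begins and ends with edges of $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cores}]
The set $S\setminus\{P\}$ is independent of the event $P\in S$. Its law is
that of $S$ conditioned on $P\notin S$, an event of probability at least
$1/2$. Lemmas~\ref{lem:many} and~\ref{lem:few} give
\[
\rho F=\E|S|
\le4\,\E r(S)+2\sum_P\rho f_P\,\Prob\{S\text{ catches }P\}
\le8\,\E r(S).\qedhere
\]
\end{proof}

\subsection{Reaching the sampled tips}\label{sec:arms}

For a vertex $v$ in a blossom $B$, let $P_v$ be the lexicographically first
shortest alternating path in $B$ from the base to $v$ with an even number of
edges. Define a bipartite multigraph $\Gamma$ with edge lengths. Its left
side is $\cB$. Its right side consists of $I$ and a \emph{tip node}
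$\hat v$ for every vertex $v$ in a blossom. It has three kinds of edges:
\begin{itemize}
\item an edge of length zero from each blossom with a matched base to the
mate of that base;
\item an edge $Bi$ of length $\len{P_v}+1$ for each edge $vi\notin M$ with
$v\in B$ and $i\in I$;
\item an edge $B\hat v$ of length $\len{P_v}$ for each $v\in B$.
\end{itemize}
The edges of the first kind form a matching $M_\Gamma$. A \emph{route} is an
$M_\Gamma$-augmenting path. It leads from a blossom with a free base to a
tip node, and its length is the sum of its edge lengths. Disjoint routes
expand to disjoint arms of the same lengths. Conversely, each arm gives a
route of no greater length through the same blossoms.

Let $W_P$ be the pair of tip nodes of a packed path $P$, and let
$W_S=\bigcup_{P\in S}W_P$. Put $\Lambda=2L/\rho$.

\begin{proposition}\label{prop:arms}
The maximum number of disjoint routes of length at most $\Lambda$ that end
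in $W_S$ has expectation at least $(2-5\rho)\rho F$.
\end{proposition}
\begin{proof}
For a set $W$ of tip nodes, let $g(W)$ be the maximum of
$\sum(1-\text{length}/\Lambda)$ over families of disjoint routes ending in
$W$. It suffices to bound $\E g(W_S)$ from below.

Equivalently, $g(W)$ is the maximum of the number of matched tip nodes minus
the total length divided by $\Lambda$, over matchings that cover $I$ and
use only tip nodes in $W$. Indeed, the symmetric difference of such a
matching with $M_\Gamma$ contains a route to each matched tip node. Covering
$I$ can be enforced by adding a large constant to the weights of its edges.
By Theorem~\ref{thm:shapley}, $g$ is monotone and submodular. Write
$g(W'\mid W)=g(W'\cup W)-g(W)$.

For each packed path $P$, add to $\Gamma$ a new edge, its \emph{bridge},
between the blossoms of its tips $v$ and $v'$. Give it length
$\len{P_v}+\len{P_{v'}}$. The two arms and the bridge form an
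$M_\Gamma$-augmenting path of length at most $2L=\rho\Lambda$. An arm
contains the base of each blossom that it visits, so $f$ is a packing of
these paths. Corollary~\ref{cor:cone}, with weights $f_P/2$, gives a random
matching that covers $I$ and has expected length at most $\rho\Lambda F/2$.
Let $X$ be the set of paths whose bridges it uses, so that
$\Prob\{P\in X\}=f_P/2$. Replacing each bridge by its two tip edges shows
that $\E g(W_X)\ge F-\rho F/2$.

For every fixed $W$, submodularity and monotonicity now give
\[
\sum_Pf_P\,g(W_P\mid W)
=2\,\E\sum_{P\in X}g(W_P\mid W)
\ge2\,\E g(W_X)-2g(W)
\ge(2-\rho)F-2g(W).
\]
They also give $g(W_S)\ge\sum_{P\in S}g(W_P\mid W_{S\setminus\{P\}})$.
Taking expectations and using independence,
\[
\E g(W_S)\ge\rho\,\E\sum_Pf_P\,g(W_P\mid W_S)
\ge\rho\bigl((2-\rho)F-2\,\E g(W_S)\bigr).
\]
Finally, $\E g(W_S)\le2\,\E|S|=2\rho F$.
\end{proof}

\section{Shortening augmenting paths}\label{sec:short}

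We now find the routes locally and flip them. The constant $C$ below does
not depend on $\sigma$, which is what the recursion needs.

\begin{theorem}[Shortening]\label{thm:short}
Let $C=2^{22}$. Let $\sigma\le1$ and $L\ge32$ be powers of two, and put
$L'=\max\{\sigma L,32\}$. Given a matching $M$, a local procedure of cost
$\Delta^{O_\sigma(L)}$ outputs a matching $M'$ with $|M'|=|M|$ such that
$\varphi=\E\,r_{L'}(M')$ satisfies
\[
r_L(M)\le C\varphi,\qquad \E|M'\setminus M|\le CL\varphi.
\]
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:barrier} with $\theta=\sigma/128$, so that
$6h\le L'$. Sample $S$ as in Section~\ref{sec:sample}, with one coin for
each path.

\emph{Packing the routes.}
Consider the routes of length at most $\Lambda$ that end in $W_S$. Each has
at most $\Lambda$ inner nodes. The routes through a given node expand to
distinct paths through one vertex of $G$. There are thus $\Delta^{O(L)}$ of
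them, and they can be listed with $\Delta^{O(L)}$ calls to the earlier
stages. Apply Theorem~\ref{thm:pack} to these routes, with unit demands and
$\eta=\rho$. Any $k$ disjoint routes force $|y|\ge(1-\rho)k$. By
\eqref{eq:gap} and Proposition~\ref{prop:arms}, the resulting packing $f'$
satisfies
\[
\E|f'|\ge(1-2\rho)(2-5\rho)\rho\,\E F.
\]
Its entries are multiples of $1/N$, where
$N=\operatorname{poly}(L\log\Delta)$.

\emph{Rounding.}
On the nodes used by routes of positive weight, form the bipartite
multigraph with multiplicities
\[
N\Bigl(\mathbf 1_{M_\Gamma}
+\sum_Yf'_Y(\mathbf 1_{M_\Gamma\oplus Y}-\mathbf 1_{M_\Gamma})\Bigr).
\]
Its degrees are at most $N$. It has at most $N\Lambda|f'|$ inner nodes, each
of degree exactly $N$, and its tip nodes have total degree $N|f'|$. Apply
Lemma~\ref{lem:halve} with $\xi=\rho/(2N\Lambda)$ to get a matching $X$.
Conditional on $f'$, in expectation $X$ covers at least $(1-\xi)|f'|$ tip
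nodes, misses at most $\rho|f'|/2$ of these inner nodes, and has length at
most $\Lambda|f'|$.

From each covered tip node, follow edges of $X$ and $M_\Gamma$ alternately.
The resulting paths are disjoint. Each is a route or stops at an inner node
missed by $X$. Keep the routes of length at most $\Lambda/\rho$. Their
conditional expected number is at least $(1-2\rho)|f'|$, so their expected
number is at least $(2-13\rho)\rho\,\E F$. Let $M'$ be obtained from $M$ by
flipping the corresponding arms. It has size $|M|$, agrees with $M$ on $U$,
and leaves the tips of these arms free.

\emph{Short paths.}
Assign each kept route to one terminal of $H_S$ that is a copy of its tip.
There are $2|S|$ terminals, so in expectation at most
$13\rho^2\,\E F\le\rho\,\E F/16$ are unassigned. Disjoint augmenting paths
in $H_S$ between assigned terminals give disjoint $M'$-augmenting paths in
$G$ of the same lengths. By Proposition~\ref{prop:cores},
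\[
\varphi\ge\rho\,\E F/16\ge2^{-15}r_L(M).
\]
At most $2|S|$ arms are flipped, so
$\E|M'\setminus M|\le2\Lambda\,\E F\le64L\varphi/\rho^2=CL\varphi$.

\emph{Cost.}
The rounding costs $\exp(O(\log^2(L\log\Delta)))\le\Delta^{O(L)}$. To find a
mate in $M'$, we follow $X\oplus M_\Gamma$ for $O(L)$ steps from the node
that contains the queried vertex. We have thus composed a constant number of
procedures, each of cost $\Delta^{O_\sigma(L)}$.
\end{proof}

\section{The LCA and the size estimator}\label{sec:lca}

\begin{definition}
An \emph{$(L,K,\kappa)$-augmenter} is a local procedure that maps any
matching $M$ to a matching $M'$ whose \emph{gain} $a=|M'|-|M|$ satisfies
\[
|M'\setminus M|\le KLa\quad\text{for every tape},
\qquad \E a\ge\kappa\,r_L(M).
\]
\end{definition}

The first condition limits how much one augmenter can lengthen the paths
left for the next. Fix the absolute constants
\[
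\kappa=2^{-9},\qquad K_0=4C/\kappa,\qquad J=2K_0,\qquad
K=K_0(8K_0)^J,\qquad \sigma=\frac1{2JK}.
\]
Throughout this section, $L\ge32$ is a power of two.

\subsection{The recursion}

\begin{lemma}[Base case]\label{lem:base}
There is a $(32,1,\kappa)$-augmenter of cost $\Delta^{O(1)}$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:pack}, with unit demands and $\eta=1/4$, to the
augmenting paths of length at most $32$. This gives
$\E|f|\ge r_{32}(M)/2$. Sample each path independently with probability
$f_P/128$, and augment along those that meet no other sampled path. A path
has at most $64$ vertices, so a sampled path is used with probability at
least $1/2$.
\end{proof}

\begin{lemma}[One recursive call]\label{lem:step}
Let $L'=\max\{\sigma L,32\}$. An $(L',K',\kappa)$-augmenter with
$K'L'\le L$ gives an $(L,K_0,1/K_0)$-augmenter whose cost is larger by a
factor $\Delta^{O(L)}$.
\end{lemma}
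\begin{proof}
Apply Theorem~\ref{thm:short} to $M$ to get $M'$, and then apply the given
augmenter to get $M''$. The gain $a=|M''|-|M|$ satisfies
$\E a\ge\kappa\varphi$ and $|M''\setminus M|\le|M'\setminus M|+La$. Augment
$M$ along the augmenting components of $M\oplus M''$ of length at most
$K_0L$. By Lemma~\ref{lem:hk}, their expected number is at least
\[
\Bigl(1-\frac1{K_0}\Bigr)\kappa\varphi-\frac{C\varphi}{K_0}
\ge\frac{\kappa\varphi}4\ge\frac{r_L(M)}{K_0}.\qedhere
\]
\end{proof}

\begin{lemma}[Amplification]\label{lem:boost}
Let $L_i=(8K_0)^iL$. Applying an $(L_i,K_0,1/K_0)$-augmenter for
$i=1,\dots,J$ in turn gives an $(L,K,1/4)$-augmenter.
\end{lemma}
\begin{proof}
Let $M_i$ be the matching after $i$ steps, and let $a_i=|M_i|-|M|$. The
gains $a_i$ are nondecreasing, and
$|M\setminus M_i|\le|M_i\setminus M|\le K_0L_ia_i$. Since $K_0L_J=KL$, the
first condition holds.

Put $r=r_L(M)$, which we may assume is positive. Let $M^*$ be obtained by
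augmenting $M$ along $r$ disjoint paths of length at most $L$. If
$a_i\le r/2$, then $|M^*\setminus M_i|\le Lr+K_0L_ir/2\le L_{i+1}r/4$, and
Lemma~\ref{lem:hk} gives $r_{L_{i+1}}(M_i)\ge r/4$. As long as
$\E a_i\le r/4$, the event $a_i\le r/2$ has probability at least $1/2$, so
$\E a_{i+1}\ge\E a_i+r/(8K_0)$. Hence $\E a_J\ge r/4$.
\end{proof}

\begin{proposition}\label{prop:aug}
There is an absolute constant $A$ such that, for every $L$, there is an
$(L,K,\kappa)$-augmenter of cost at most $\Delta^{AL}$.
\end{proposition}
\begin{proof}
Choose $A_0$ so that $\Delta^{A_0L}$ bounds the product of the cost in
Lemma~\ref{lem:base} and the factor in Lemma~\ref{lem:step}. Put
$A=2A_0JK$. Lemma~\ref{lem:base} handles $L=32$.

For $L>32$, we construct the $J$ augmenters needed in
Lemma~\ref{lem:boost} by Lemma~\ref{lem:step}. We have $L_i\le KL$, and
hence $\sigma L_i\le L/(2J)$. If $\sigma L_i\le32$, the inner augmenter
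comes from Lemma~\ref{lem:base}. Otherwise it comes from the induction
hypothesis, and $K\sigma L_i\le L_i$ as required. The exponent of $\Delta$
in the total cost is at most
\[
\sum_{i=1}^J(A_0L_i+A\sigma L_i)\le A_0JKL+AL/2=AL.\qedhere
\]
\end{proof}

\subsection{Completing the LCA guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Start from the empty matching. For $L=32,64,\dots$, apply the augmenter of
Proposition~\ref{prop:aug} $4/\kappa$ times, and stop after the first
$L\ge20/\eps$. The values of $L$ sum to $O(1/\eps)$, so the total cost is
$\Delta^{O(1/\eps)}$. For every tape, each stage defines one matching. All
answers are therefore consistent, whatever the order of the queries.

Write $\nu=\nu(G)$, and let $\delta=\nu-\E|M|$ be the current expected
deficit. Lemma~\ref{lem:hk} gives $r_L(M)\ge\nu-|M|-\nu/L$. After one
application, the new expected deficit $\delta'$ thus satisfies
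\[
\delta'-\nu/L\le(1-\kappa)(\delta-\nu/L).
\]
Since $(1-\kappa)^{4/\kappa}<1/32$, a scale that starts with
$\delta\le32\nu/L$ ends with $\delta\le2\nu/L$. By induction this applies to
every scale. At the end, $\delta\le\eps\nu/10$. The probability bound
follows from Markov's inequality for $\nu-|M|\ge0$.
\end{proof}

\subsection{The size estimator}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Make $k=\lceil\eps^{-2}\ln(2/\zeta)\rceil$ independent trials. Each trial
runs the LCA at a uniformly random vertex with a fresh tape. Output $n/2$
times the fraction of trials in which the vertex is matched. The output has
mean $\E|M|$, which is within $\eps n/20$ of $\nu(G)$. By Hoeffding's
inequality, it deviates from its mean by more than $\eps n/2$ with
probability at most $2e^{-2k\eps^2}\le\zeta$. The factor $\eps^{-2}$ is
absorbed into $\Delta^{O(1/\eps)}$.
\end{proof}

\section{Conclusion and open questions}

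Approximate matchings in general graphs can be computed locally, and their
size estimated, within the bound $\Delta^{O(1/\eps)}$ previously known for
bipartite graphs. We leave three questions open.

\paragraph{Small degrees.}
Our upper bound holds for all $\Delta$ and $\eps$, but the hypotheses of
\cite{BRR23} force $\Delta$ to grow with $1/\eps$. We prove no lower bound
outside that range. Are $2^{\Omega(1/\eps)}$ queries necessary when
$\Delta=3$?

\paragraph{Distributed rounds.}
Our algorithm reads few vertices, but they may be far from the query. Can
an integral $(1-\eps)$-approximate matching of a general graph be computed
in $O(\eps^{-1}\log\Delta)$ rounds of the LOCAL model, as \cite{CR26}
achieves for fractional matchings?

\paragraph{Weights.}
Does the same query bound hold for maximum weight matching? Improvements
may then come from alternating cycles, which contain no free vertex to move.

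\end{document}
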